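\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\mff}{\mathfrak{f}}
\newcommand{\lri}{\mathfrak{o}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\hgt}{ht}

\begin{document}
\title{The degree of subgroup growth of free nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the asymptotic subgroup growth of all free class-$2$-nilpotent groups, and of all free nilpotent groups of Hirsch length greater than~$71$. Our formula for the degree of growth fails at Hirsch length~$71$. For class two and $d$ generators, we also express the local subgroup zeta functions through cones of dimension less than $d$, in place of $\binom{d+1}{2}$. We prove the conjecture of Siconolfi, Vantomme, and Voll on functional equations for overlap type zeta functions and answer their question on the no-overlap zeta function.
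\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

\subsection{Setup}
Let $c,d\ge2$, let $F_{c,d}$ be the free nilpotent group of class $c$ and rank~$d$, and let $a_n$ be its number of subgroups of index~$n$. Its \emph{subgroup zeta function} is
\[
\zeta_{F_{c,d}}(s)=\sum_{n\ge1}a_nn^{-s}=\prod_{p\text{ prime}}\zeta_{F_{c,d},p}(s).
\]
Let $\mff_{c,d}$ be the corresponding free nilpotent Lie ring. By \cite{GSS}, each Euler factor is rational in $p^{-s}$. For almost all $p$, and for all $p$ if $c=2$, it also enumerates the finite-index subalgebras of $\mff_{c,d}(\Z_p)=\mff_{c,d}\otimes\Z_p$.

The abscissa of convergence $\alpha(F_{c,d})$ is the \emph{degree of subgroup growth}. By \cite[Thm.~1.1]{dSG}, the zeta function continues meromorphically a little beyond the line $\operatorname{Re}s=\alpha(F_{c,d})$, and its only pole on this line is the real one. If that pole has order $\beta$, then for some $C>0$,
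\begin{equation}\label{eq:asy}
\sum_{n\le X}a_n\sim C\,X^{\alpha(F_{c,d})}(\log X)^{\beta-1}.
\end{equation}

The ranks $r_1,\dots,r_c$ of the homogeneous components of $\mff_{c,d}$ are determined by Witt's formula $\sum_{i\mid n}ir_i=d^n$. Put $R_i=r_1+\dots+r_i$, so that $h=R_c$ is the Hirsch length. In class two we write $d'=\binom d2$ and $D=h=\binom{d+1}2$.

\subsection{Main results}
In class two, one rational function $\zeta_{\mff_{2,d}}(q,t)$ yields all Euler factors, upon setting $(q,t)=(p,p^{-s})$. The main theorem of Siconolfi, Vantomme, and Voll \cite[Thm.~4.25]{SVV} writes it as a sum over cones of dimension up to~$D$, at least one for each Dyck word of length~$2d'$. In Theorem~\ref{thm:formula} we carry out the summation over the centre in closed form. What remains is a family of $d^{O(d)}$ cones of dimension less than~$d$, whose generating functions are evaluated at $2^{d'}$ explicit points.

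The same authors split $\zeta_{\mff_{2,d}}$ into \emph{overlap type zeta functions} $\zeta^w_{\mff_{2,d}}$, indexed by Dyck words~$w$. They conjecture that each summand satisfies the functional equation of the whole \cite[Conj.~5.12]{SVV}, and establish this for the trivial word and for $d\le4$. We prove the conjecture in Theorem~\ref{thm:funeq}.

Our principal result determines the exponents in \eqref{eq:asy}. Put $e=1$ for odd $c$ and $e=2$ for even $c$. Let $\eps_i$ be $1$, $\frac12$, or $0$ according as $i<c/2$, $i=c/2$, or $i>c/2$, and define
\begin{equation}\label{eq:alpha}
m=\sum_{i=1}^c\eps_ir_i,\qquad
\alpha_{c,d}=\max_{j\in\N_0}\frac{j(h-j)+1/e}{m+j}.
\end{equation}
Theorem~\ref{thm:two} states that, for all $d\ge5$,
\[
\alpha(F_{2,d})=\alpha_{2,d}=\max_{j\in\N_0}\frac{2j(D-j)+1}{d+2j}
\qquad\text{and}\qquad\beta=1.
\]
This number is $d(d+3)/2-d\sqrt{d+2}+O(d^{-3/2})$. For $d=2,3,4$ the degrees are $2$, $7/2$, and $5$. It is asked in \cite[Rem.~5.3]{SVV} whether the subalgebras without overlap already account for the degree of growth. They do if and only if $d\notin\{3,4\}$; see Corollary~\ref{cor:no}.

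Theorem~\ref{thm:main} covers every class. It states that
\[
\alpha(F_{c,d})=\alpha_{c,d}\qquad\text{whenever }h>71,
\]
and it determines~$\beta$. The bound on $h$ is optimal, as the equality fails for $F_{8,2}$, which has Hirsch length~$71$; see Proposition~\ref{pro:sharp}. Ten groups lie outside the scope of our theorems: $F_{c,2}$ for $3\le c\le8$, and $F_{3,3}$, $F_{4,3}$, $F_{3,4}$, $F_{3,5}$. The zeta function of $F_{3,2}$ is known \cite[Thm.~2.35]{dSW}. We do not determine the degrees of the other nine.

\subsection{Related work}
The Euler factors of $\zeta_{F_{2,d}}$ are known explicitly for $d\le4$; see \cite[Sec.~7]{SVV} and its references. The degree of \emph{normal} subgroup growth of $F_{2,d}$ was found in \cite{V05}. To determine abscissae of convergence, even for special families, is Problem~4.5 in \cite{V11}. General bounds for subgroup growth are $\alpha\ge h/6$ \cite[Thm.~5.6.6]{LS} and $\alpha\le h-1/\max(2,c-1)$ \cite[Thm.~A]{Su}. Our lower bound rests on the familiar device of counting inside a large abelian section. The work lies in the matching upper bound.

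The functional equation of $\zeta_{\mff_{2,d}}$ itself is an instance of \cite{V10}. Shen and Voll \cite{ShV} recently found the subgroup zeta functions and growth of the higher Heisenberg groups; their first formula, like ours, is a sum of $2^n$ specializations of one function. The pole at $s=0$, also studied in \cite{SVV}, has since been treated for graded nilpotent algebras in \cite{Reu}, and we do not consider it.

\subsection{Organization and notation}
Section~\ref{sec:prelim} collects our tools. The local results are in Sections~\ref{sec:formula} and~\ref{sec:overlap}. Sections~\ref{sec:two} and~\ref{sec:high} treat growth in class two and in higher class. Section~\ref{sec:comp} verifies the numerical inequalities on which Section~\ref{sec:high} relies. We write $[n]=\{1,\dots,n\}$, and $|x|$ for the sum of the entries of a tuple~$x$. Implied constants may depend on $c$ and $d$, but never on~$p$.

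\begin{center}
\begin{tabular}{lll}
Notation & Meaning & Location\\\hline
$B(\mu,\nu)$ & number of submodules of type $\nu$ & \eqref{eq:birk}\\
$n^\pm$, $\hgt$ & exponents of triangular bases, height & Section~\ref{ss:tri}\\
$u$, $f$, $G$ & $h-\alpha$ and two associated functions & Section~\ref{ss:red}\\
$\delta_l$ & elementary divisors of $[H,H]$ & Section~\ref{ss:red}\\
$k$, $v$, $\tau$ & $\lfloor c/2\rfloor$, $R_k$, and $v-m$ & Section~\ref{sec:high}
\end{tabular}
\end{center}

\section{Preliminaries}\label{sec:prelim}

\subsection{Counting submodules}
Let $\lri$ be a compact discrete valuation ring with maximal ideal $\mathfrak p$ and residue field of cardinality~$q$. A finite $\lri$-module of type $\mu$ has
\begin{equation}\label{eq:birk}
B(\mu,\nu)=\prod_{i\ge1}q^{\nu_i'(\mu_i'-\nu_i')}\binom{\mu_i'-\nu_{i+1}'}{\nu_i'-\nu_{i+1}'}_{q^{-1}}
\end{equation}
submodules of type $\nu\le\mu$, and equally many with quotient of type~$\nu$ \cite{Bu}. Primes denote conjugate partitions. If $\mu$ has at most $n$ parts, then the product of the Gaussian binomials lies between $1$ and $(1-q^{-1})^{-n}\le2^n$.

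Put $S_\mu(x)=\sum_{\nu}B(\mu,\nu)x^{|\nu|}$. Recursions for these polynomials are due to Stehling \cite{Ste} and Ramar\'e \cite{Ra}. We prove the form we need.

\begin{lem}\label{lem:rec}
With $\hat\mu=(\mu_2,\dots,\mu_n)$, we have
\[
(1-x)S_\mu(x)=S_{\hat\mu}(qx)-x^{\mu_1+1}q^{|\hat\mu|}S_{\hat\mu}(x/q).
\]
\end{lem}
\begin{proof}
Write the module as $\lri/\mathfrak p^{\mu_1}\oplus A$. A submodule is given by its intersection $A'$ with $A$, the length $i\le\mu_1$ of its projection to the first summand, and an element of $A/A'$ killed by~$\mathfrak p^i$. Telescoping in $i$ gives
\[
(1-x)S_\mu(x)=\sum_{A'}\sum_{a\in A/A'}x^{\len(A'+\lri a)}-x^{\mu_1+1}\sum_{A'}|A/A'|\,x^{\len A'}.
\]
The pairs $(A',a)$ with $A'+\lri a=A''$ correspond to the $q^{\len A''}$ homomorphisms $A''\to\operatorname{Frac}(\lri)/\lri$. So the first sum is $S_{\hat\mu}(qx)$.
\end{proof}

\subsection{Half-open cones}
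For $K\subseteq\R^n$ let $K(\mathbf z)$ be the generating function of $K\cap\Z^n$. Let $C$ be the interior of a pointed rational cone of dimension~$n$, and let $\xi\in\R^n$ lie on none of its facet hyperplanes. Put
\[
C^\xi=\{x\in\Z^n\mid x+\epsilon\xi\in C\text{ for all small }\epsilon>0\}.
\]
The following is a form of Stanley's reciprocity theorem \cite{Sta}; cf.\ \cite[Ch.~5]{BS}.

\begin{pro}\label{pro:recip}
As rational functions, $C^\xi(\mathbf z^{-1})=(-1)^nC^{-\xi}(\mathbf z)$.
\end{pro}
\begin{proof}
Triangulate the cone and move $\xi$ slightly, off all walls. Then $C^{\pm\xi}$ is the disjoint union of the analogous sets for the maximal simplicial cones. For a simplicial cone with integral generators $v_i$, the map $x\mapsto\sum v_i-x$ exchanges the two half-open fundamental parallelepipeds.
\end{proof}

\subsection{Triangular bases of lattices}\label{ss:tri}
A lattice $M\subset\Q_p^r$ has a basis whose $b$-th vector lies in $p^{n_b^+}\be_b+\sum_{a>b}\Q_p\be_a$. It has another whose $b$-th vector lies in $p^{n_b^-}\be_b+\sum_{a<b}\Q_p\be_a$. The tuples $n^\pm=n^\pm(M)$ are unique, and $|n^+|=|n^-|$. Put $\hgt=\sum_b(b-1)(n_b^+-n_b^-)$.

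\begin{lem}\label{lem:GK}
There are at most $(1+\hgt)^{r^2}p^{\hgt}$ lattices with given $n^+$ and $n^-$. There are none if $\hgt<0$, and $\hgt=0$ forces $M=\bigoplus_b p^{n_b^+}\Z_p\be_b$.
\end{lem}
\begin{proof}
For fixed $n^+$, the Gindikin--Karpelevich formula (\cite{La}; cf.\ \cite[Thm.~1.2]{BFK}) states that
\[
\sum_{M:\ n^+(M)=n^+}\mathbf z^{\,n^+-n^-(M)}=\prod_{a<b}\frac{1-p^{b-a-1}z_b/z_a}{1-p^{b-a}z_b/z_a}.
\]
Each factor equals $1+(1-p^{-1})\sum_{i\ge1}(p^{b-a}z_b/z_a)^i$. Now compare coefficients.
\end{proof}

\begin{lem}\label{lem:rearr}
Let $M\subseteq\Z_p^r$ and $x_1,\dots,x_r\ge0$. The elementary divisors $p^{\lambda_b}$ of $M$ may be numbered so that $\sum x_b\lambda_b\le\sum x_bn_b^\pm$.
\end{lem}
\begin{proof}
A sum of $l$ of the $n_b^\pm$ is the valuation of a principal minor, so it is at least the sum of the $l$ smallest $\lambda_b$. Order $\lambda$ oppositely to $x$ and sum by parts.
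\end{proof}

\subsection{Free Lie algebras}
Let $\bar L=\bigoplus\bar L_i$ be the free Lie algebra of rank $d$ over~$\mathbb F_p$, inside the free associative algebra. The \emph{leading word} of a non-zero homogeneous element of $\bar L$ is the lexicographically least word occurring in it. It is a Lyndon word. See \cite[Ch.~4,~5]{Re} for this and for Hall bases, and \cite{SVL} for more on part~(i) below.

\begin{lem}\label{lem:lie}
\begin{enumerate}
\item[(i)] The sum of the spaces $[\bar L_i,\bar L_j]$ with $i\le j\le2i$ is direct. The bracket is injective on $\bigwedge^2\bar L_i$ and on $\bar L_i\otimes\bar L_j$ for $i<j<2i$. If $d=2$, it is also injective on $\bar L_3\otimes\bar L_6$ and $\bar L_1\otimes\bar L_6$.
\item[(ii)] If $z,z'$ have leading words $x\ne y$, then $[z,z']$ has leading word $\min(xy,yx)$. For fixed lengths $i<j$ of $x$ and $y$, a word arises in this way from at most two pairs $(x,y)$, and these differ in~$x$. For $i=j$ it arises from at most one set $\{x,y\}$.
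\end{enumerate}
\end{lem}
\begin{proof}
(i) Take a Hall basis ordered compatibly with degree, and basis elements $a<b$ of degrees $i\le j\le2i$. Then $[b,a]$ belongs to the basis unless $b=[b',b'']$ with $b'>b''>a$, all three of degree~$i$. In that case $[b,a]=[[b',a],b'']-[[b'',a],b']$ is a difference of basis elements. So $[\bar L_i,\bar L_j]$ is spanned by basis elements of degree $i+j$ with right factor of degree~$i$. The exceptional case requires $j=2i$ and $r_i\ge3$, whereas $r_3=2$ for $d=2$. Finally, $\bar L_1\otimes\bar L_6\to\bar L_7$ is onto, and for $d=2$ both sides have dimension~$18$.

(ii) Distinct Lyndon words do not commute, and a Lyndon word cannot have $x$ as both a proper prefix and a suffix.
\end{proof}

\subsection{Euler products}
We call a quantity depending on $p$ and $N\in\N$ \emph{negligible} with respect to $\alpha$ if it is $O(N^{O(1)}p^{(\alpha-\eta)N-1})$ for some fixed $\eta>0$.

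\begin{lem}\label{lem:euler}
Let $\beta\ge1$ and $N_1,\dots,N_\beta\in\N$. Suppose that $\mff_{c,d}(\Z_p)$ has $\#\{i\mid N_i=N\}\,p^{\alpha N-1}$ subalgebras of index $p^N$, up to a negligible error. Then $\alpha(F_{c,d})=\alpha$, and the pole at $\alpha$ has order~$\beta$.
\end{lem}
\begin{proof}
Let $Z(s)$ be the product of the Euler factors outside a sufficiently large finite set $S$ of primes. Then $Z(s)/\prod_i\zeta(N_i(s-\alpha)+1)$ is an absolutely convergent product without zeros on a half-plane $\operatorname{Re}s>\alpha-\eta'$. So $Z$ has abscissa $\alpha$, a pole of order $\beta$ there, and no zero with $\operatorname{Re}s\ge\alpha$.

Let $\sigma$ be the largest abscissa of the factors with $p\in S$, attained at $p_0$. It suffices to show $\sigma<\alpha$. Otherwise $\sigma=\alpha(F_{c,d})$. Choose a non-zero multiple $y$ of $2\pi/\log p_0$ with $p^{iy}$ close to $1$ for all $p\in S$. At $\sigma+iy$ the factor at $p_0$ has a pole, and no other factor vanishes. This contradicts \cite[Thm.~1.1]{dSG}.
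\end{proof}

\section{The subalgebra zeta function of $\mff_{2,d}$}\label{sec:formula}

This section proves our formula for $\zeta_{\mff_{2,d}}(q,t)$. For a partition $\lambda=(\lambda_1\ge\dots\ge\lambda_d)$, let $I(\lambda)=\{i<d\mid\lambda_i>\lambda_{i+1}\}$. Let $\mu=\mu_\lambda$ be the partition with the $d'$ parts $\lambda_i+\lambda_j$, $i<j$. We start from \cite[Prop.~4.4]{SVV}, which goes back to \cite{GSS}:
\begin{equation}\label{eq:GSS}
\zeta_{\mff_{2,d}}(q,t)=\sum_\lambda\binom d{I(\lambda)}_{q^{-1}}q^{\sum_i(d+1-2i)\lambda_i}\,t^{|\lambda|}\sum_{\nu\le\mu_\lambda}B(\mu_\lambda,\nu)(q^dt)^{|\nu|}.
\end{equation}

\begin{dfn}
The hyperplanes $\lambda_i=\lambda_j$ and $\lambda_i+\lambda_j=\lambda_{i'}+\lambda_{j'}$ cut the cone $\lambda_1\ge\dots\ge\lambda_d=0$ into a set $\mathcal K$ of relatively open cones. On each $K\in\mathcal K$ the set $I(\lambda)=I_K$ is constant. Fix a list $E_1,\dots,E_{d'}$ of the two-element subsets of $[d]$ such that $\mu_a=\sum_{i\in E_a}\lambda_i$ on~$K$. For $J\subseteq[d']$, $a\in[d']$, and $i\in[d]$, put $k_a=|J\cap[a-1]|$ and
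\[
x_a=q^{d+a-1-2k_a}t,\qquad
y_a=\begin{cases}q^{k_a}x_a&a\in J,\\ q^{k_a}&a\notin J,\end{cases}\qquad
z_i=q^{d+1-2i}\,t\prod_{a:\,i\in E_a}y_a .
\]
\end{dfn}

There are $O(d^4)$ hyperplanes, so $|\mathcal K|=d^{O(d)}$.

\begin{thm}\label{thm:formula}
For all $d\ge2$,
\[
\zeta_{\mff_{2,d}}(q,t)=\sum_{J\subseteq[d']}\frac{\prod_{a\in J}(-x_a)}{\bigl(1-t^d(y_1\cdots y_{d'})^2\bigr)\prod_{a=1}^{d'}(1-x_a)}\sum_{K\in\mathcal K}\binom d{I_K}_{q^{-1}}K(z_1,\dots,z_d).
\]
\end{thm}
\begin{proof}
Apply Lemma~\ref{lem:rec} $d'$ times, starting with $x=q^dt$. Let $J$ record the steps at which the second term is chosen. The argument at step $a$ is then $x_a$, and we obtain
\[
S_\mu(q^dt)=\sum_{J}\frac{\prod_{a\in J}(-x_a)}{\prod_a(1-x_a)}\prod_ay_a^{\mu_a}.
\]
Insert this in \eqref{eq:GSS}. Each $\lambda$ is uniquely the sum of $\lambda_d\cdot(1,\dots,1)$ and a point of some~$K$. The sum over $\lambda_d$ is geometric, with ratio $z_1\cdots z_d=t^d(y_1\cdots y_{d'})^2$.
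\end{proof}

\begin{exm}
For $d=2$ we recover the zeta function of the Heisenberg group:
\[
\frac1{1-q^2t}\left(\frac1{(1-t)(1-qt)}-\frac{q^2t}{(1-q^2t^2)(1-q^3t^2)}\right).
\]
\end{exm}

\section{Overlap type zeta functions and functional equations}\label{sec:overlap}

We recall the overlap types and prove a functional equation for each of them. Write a Dyck word of length $2d'$ as
\[
w=\mathsf0^{P_1}\mathsf1^{Q_1}\mathsf0^{P_2-P_1}\mathsf1^{Q_2-Q_1}\cdots\mathsf0^{P_r-P_{r-1}}\mathsf1^{Q_r-Q_{r-1}},
\]
with positive exponents, $Q_i\le P_i$, and $P_r=Q_r=d'$. Put $Q_0=0$ and $l_i=Q_i-Q_{i-1}$. A pair $(\lambda,\nu)$ has \emph{overlap type} $w$ if
\begin{equation}\label{eq:type}
\mu_{P_i}\ge\nu_{Q_{i-1}+1}\quad(i\le r),\qquad \nu_{Q_i}>\mu_{P_i+1}\quad(i<r).
\end{equation}
The function $\zeta^w_{\mff_{2,d}}(q,t)$ is the part of \eqref{eq:GSS} coming from these pairs \cite[Sec.~5.1]{SVV}. The type $\mathsf0^{d'}\mathsf1^{d'}$ is called \emph{no overlap}.

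\begin{thm}\label{thm:funeq}
For all $d\ge2$ and all Dyck words $w$ of length $2d'$,
\[
\zeta^w_{\mff_{2,d}}(q^{-1},t^{-1})=(-1)^Dq^{\binom D2}t^D\,\zeta^w_{\mff_{2,d}}(q,t).
\]
\end{thm}
\begin{proof}
Divide the coordinates of $x=(\lambda,\nu)\in\R^D$ into consecutive blocks of sizes $d,l_1,\dots,l_r$. Let $W=S_d\times S_{l_1}\times\dots\times S_{l_r}$, with length function $\ell$ and longest element~$\sigma_0$. Put
\begin{gather*}
B_w(Y)=\prod_{i=1}^r\binom{P_i-Q_{i-1}}{l_i}_Y,\\
A(x)=\sum_i(d+1-2i)\lambda_i+\sum_{a,b}\min(\mu_a,\nu_b)+\sum_b(d+1-2b)\nu_b .
\end{gather*}
If $x$ has type $w$ and $j>0$ is a part of $\nu$ in the block of size $l_i$, then $\mu'_j=P_i$. Hence the Gaussian binomials in \eqref{eq:birk} multiply to $B_w(q^{-1})$ times one Gaussian multinomial for each block of~$\nu$. By the standard descent formula for multinomials, the summand of $x$ in \eqref{eq:GSS} is
\[
B_w(q^{-1})\,q^{A(x)}t^{|x|}\sum_\sigma q^{-\ell(\sigma)},
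\]
where $\sigma\in W$ has descents only at positions where $x$ strictly decreases.

Consider the arrangement defined by the non-zero linear forms among
\[
\lambda_i,\quad\nu_b,\quad\lambda_i-\lambda_j,\quad\nu_a-\nu_b,\quad\lambda_i+\lambda_j-\nu_b,\quad\lambda_i+\lambda_j-\lambda_{i'}-\lambda_{j'}.
\]
Each takes the value $0$ or $1$ at $\one=(1,\dots,1)$. Let $\mathcal C$ be the set of open chambers on which $\lambda$ and $\nu$ are positive and decreasing and \eqref{eq:type} holds. On $C\in\mathcal C$ the function $A$ agrees with a linear form $A_C$, and
\[
A_C(\one)=\sum_il_i\bigl(P_i+2(d'-P_i)\bigr)+dd'-d'^2=d'^2+dd'-\sum_il_iP_i
\]
does not depend on~$C$. For $\xi$ off the arrangement, put $Z_\xi(q,t)=\sum_{C\in\mathcal C}\sum_{x\in C^\xi}q^{A_C(x)}t^{|x|}$.

For each $\sigma\in W$ choose $\xi_\sigma$ close to $\one$ and off the arrangement, such that within the blocks it increases exactly at the descents of~$\sigma$. Moving in the direction $\xi_\sigma$ raises each $\mu_a$ about twice as fast as each~$\nu_b$, which breaks ties as in \eqref{eq:type}. So $x\in\Z^D$ lies in some $C^{\xi_\sigma}$, necessarily unique, if and only if it is a pair of partitions of type $w$ that strictly decreases at all descents of~$\sigma$. Therefore
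\begin{equation}\label{eq:Z}
\zeta^w_{\mff_{2,d}}(q,t)=B_w(q^{-1})\sum_{\sigma\in W}q^{-\ell(\sigma)}Z_{\xi_\sigma}(q,t).
\end{equation}

Let $\xi=\xi_\sigma$ and $\xi'=2\cdot\one-\xi$. For $x\in\Z^D$ and each defining form $\phi$, the numbers $\phi(x-\epsilon\xi)$ and $\phi(x-\one+\epsilon\xi')$ have the same sign. Indeed, they are equal if $\phi(\one)=0$. If $\phi(\one)=1$, each is positive exactly when $\phi(x)\ge1$. Thus $C^{-\xi}=\one+C^{\xi'}$, and Proposition~\ref{pro:recip} gives
\[
Z_\xi(q^{-1},t^{-1})=(-1)^Dq^{A_C(\one)}t^DZ_{\xi'}(q,t).
\]
Now $\xi'$ is a valid choice for $\xi_{\sigma_0\sigma}$, the length of $\sigma_0\sigma$ is $\ell(\sigma_0)-\ell(\sigma)$, and $B_w$ is palindromic. So \eqref{eq:Z} yields the functional equation, with $q$ raised to the power $A_C(\one)+\deg B_w+\ell(\sigma_0)$. This exponent equals
\[
d'^2+dd'+d'-\sum_i\left(l_iQ_i-\binom{l_i}2\right)=d'^2+dd'+d'-\binom{d'+1}2=\binom D2.\qedhere
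\]
\end{proof}

\section{Subgroup growth in class two}\label{sec:two}

In Section~\ref{ss:red} we set up the count for arbitrary $c$. In Section~\ref{ss:two} we complete it for $c=2$.

\subsection{Reduction to subalgebras containing the centre}\label{ss:red}
Write $L=\mff_{c,d}(\Z_p)=L_1\oplus\dots\oplus L_c$. Fix a real number $\alpha\le h-1$, the candidate for the abscissa. Put $u=h-\alpha$ and, for real $x\ge0$,
\[
f(x)=\max_{j\in\N_0}j(u-x-j),\qquad G(x)=f(0)-f(x).
\]
The function $G$ is concave, and $G(x)=f(0)$ for $x\ge u-1$. We have $(u^2-1)/4\le f(0)\le u^2/4$. If $\alpha=\alpha_{c,d}$, then
\begin{equation}\label{eq:f0}
f(0)=m\alpha-1/e,
\end{equation}
and $j(u-j)$ is maximal for the same $j$ as in \eqref{eq:alpha}. There is one such $j$, unless $u$ is an odd integer, in which case there are two.

\begin{dfn}
A sequence $(\omega_l)_{l\ge1}$ of non-negative reals is \emph{admissible} if its sum is $f(0)$ and $\omega_1+\dots+\omega_l\le G(l)$ for all~$l$.
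\end{dfn}

By concavity, the second condition holds if all terms are at most $f(0)/(u-1)$.

Let $H$ be a finite-index subalgebra containing~$L_c$. Let $\delta_1\le\dots\le\delta_h\le\infty$ be the valuations of the elementary divisors of $[H,H]$ in~$L$. We agree that $0\cdot\infty=0$.

\begin{lem}\label{lem:count}
Let $(\omega_l)$ be admissible. The number of subalgebras $\Lambda$ with $\Lambda+L_c=H$ and $H/\Lambda$ of type $\nu$ is at most $2^hp^{\alpha|\nu|+\sum_l\omega_l\delta_l}$. It is zero unless $|\nu|\le2h\log_p|L:H|$.
\end{lem}
\begin{proof}
As $L_c$ is central, $\Lambda\supseteq[\Lambda,\Lambda]=[H,H]$. Put $l_i=\#\{l\mid\delta_l<i\}$. Since $H/[H,H]$ embeds in $L/[H,H]$, the module $p^{i-1}(H/[H,H])$ needs at most $h-l_i$ generators. By \eqref{eq:birk}, there are at most $2^hp^E$ choices for $\Lambda$, where
\[
E-\alpha|\nu|=\sum_{i\ge1}\nu_i'(u-l_i-\nu_i')\le\sum_{i\ge1}f(l_i)\le\sum_{i\ge1}\sum_{l>l_i}\omega_l=\sum_l\omega_l\delta_l .
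\]
Finally, $H/\Lambda\cong L_c/(\Lambda\cap L_c)$ and $[H,H]\supseteq|L:H|^2L_c$.
\end{proof}

The main terms come from the lattice $L^*=\bigoplus_ip^{e\eps_i}L_i$, which has index $p^{em}$.

\begin{lem}\label{lem:star}
Suppose that $\alpha=\alpha_{c,d}\ge R_{c-1}$. The subalgebras with $\Lambda+L_c=L^*$ satisfy the counting hypothesis of Lemma~\ref{lem:euler}, with $\beta=1$ if the maximum in \eqref{eq:alpha} is attained once, and $\beta=e+1$ otherwise.
\end{lem}
\begin{proof}
We have $\eps_i+\eps_j\ge1+\eps_{i+j}$ for $i+j\le c$, and so $p^eL_c\subseteq[L^*,L^*]\subseteq p^eL^*$. Thus a lattice $\Lambda$ with $\Lambda+L_c=L^*$ is a subalgebra if and only if $p^e$ kills $L^*/\Lambda$. The possible types $\nu$ of this quotient are the finitely many $\nu\le(e,\dots,e)$ with $r_c$ parts. Each occurs for
\[
B((e,\dots,e),\nu)\,p^{R_{c-1}|\nu|}=p^{\sum_{i\le e}\nu_i'(h-\nu_i')}\bigl(1+O(p^{-1})\bigr)
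\]
lattices, of index $p^N$ with $N=em+|\nu|$. By \eqref{eq:f0} the exponent is at most $\alpha N-1$, with equality exactly when $\nu'_1,\dots,\nu'_e$ all maximize $j(u-j)$. The maximizers satisfy $j\le(u+1)/2\le r_c$, so all such $\nu$ occur.
\end{proof}

\subsection{The degree of growth of $F_{2,d}$}\label{ss:two}

\begin{thm}\label{thm:two}
For $d\ge5$ we have $\alpha(F_{2,d})=\alpha_{2,d}$ and $\beta=1$. For $d=2,3,4$, the pair $(\alpha(F_{2,d}),\beta)$ is $(2,2)$, $(7/2,1)$, and $(5,1)$, respectively.
\end{thm}
\begin{proof}
Let $\alpha$ be the claimed abscissa. Here we list the elementary divisor type of $H/L_2$ in $L/L_2$ in increasing order, $0=\lambda_0\le\lambda_1\le\dots\le\lambda_d$. At most $2^dp^{\sum(2i-d-1)\lambda_i}$ lattices $H$ have this type, and their finite $\delta_l$ are the sums $\lambda_i+\lambda_j$, $i<j$.

Attach weights $\omega_{ij}$ to the two-element subsets of $[d]$ such that their decreasing rearrangement $(\omega_l)$ is admissible. Then $\sum\omega_l\delta_l\le\sum_ix_i\lambda_i$, where $x_i=\sum_{j\ne i}\omega_{ij}$. By Lemma~\ref{lem:count}, the number of subalgebras with given $\lambda$ and $\nu$, and index $p^N$, is
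\[
O\bigl(p^{\alpha N+\sum_{l=0}^{d-1}\gamma_l(\lambda_{l+1}-\lambda_l)}\bigr),\qquad
\gamma_l=\sum_{i>l}x_i-(d-l)(\alpha-l).
\]
We shall find weights for which one $\gamma_l$ equals $-1$ and the others are smaller. As $N\le(2h+1)|\lambda|$, all non-zero $\lambda$ but one then contribute negligibly in total.

For $d\le8$ and $d\ne5$, give the $l$-th member of the list $12,13,23,14,24,34,15,\dots$ the weight $f(l-1)-f(l)$. For $d=5$ take
\[
13\cdot(\omega_{12},\omega_{13},\omega_{23},\omega_{14},\omega_{24},\omega_{15},\omega_{34},\omega_{25})=(52,41,37,30,22,19,11,4),
\]
and zero otherwise. This is admissible, since $13f(l)=216,164,123,84,56,30,15,2,0$ for $l=0,\dots,8$. We obtain the following values, rounded up for $d\ge6$.
\[
\begin{array}{c|c|l}
d&\alpha&\gamma_0,\dots,\gamma_{d-1}\\\hline
2&2&-4,\ -1\\
3&7/2&-15/2,\ -7/2,\ -1\\
4&5&-8,\ -5,\ -2,\ -1\\
5&89/13&-1,\ -14/13,\ -14/13,\ -14/13,\ -14/13\\
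6&161/16&-1,\ -1.8,\ -2.6,\ -4.5,\ -6.2,\ -5\\
7&295/21&-1,\ -4,\ -8,\ -12,\ -14,\ -14,\ -8\\
8&487/26&-1,\ -8,\ -14,\ -20,\ -26,\ -28,\ -24,\ -11
\end{array}
\]

For $d\ge9$ take
\[
\omega_{ij}=\frac{f(0)}{d'}+\frac94\cdot\frac{d+1-i-j}{d-2}.
\]
Choosing $j=d$ in \eqref{eq:alpha} shows $\alpha>2d'/3\ge d+15$. Hence $f(0)=(d\alpha-1)/2>9d'/4$, so the weights are positive, and $u\ge2\sqrt{f(0)}>15$. The numbers $u+1$ and $d'+1-u=\alpha-d+1$ are at least $16$ and sum to $d'+2$. Their product is therefore at least $16(d'-14)\ge9d'$, and
\[
\frac{f(0)}{u-1}-\frac{f(0)}{d'}\ge\frac{(u+1)(d'+1-u)}{4d'}\ge\frac94 .
\]
So the weights are admissible. We have $x_i=\alpha-1/d+\frac98(d+1-2i)$, whence $\gamma_l=-(d-l)(1/d+l/8)$. This is $-1$ for $l=0$ and smaller for $l>0$.

For $d\ge5$ the remaining type is $\lambda=(1,\dots,1)$, that is, $H=L^*$, and Lemma~\ref{lem:star} applies. Were $u$ an odd integer, then $f(0)=(u^2-1)/4$, and \eqref{eq:f0} would give $(u+d)^2=(d+1)(d^2+d-1)$. The two factors are coprime, and the second lies strictly between $d^2$ and $(d+1)^2$. Hence $\beta=1$.

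For $d\le4$ the remaining type is $(0,\dots,0,1)$. By \eqref{eq:GSS} it gives $p^{d-1+j(2d-1-j)}(1+O(p^{-1}))$ subalgebras of index $p^{1+j}$ for $0\le j<d$. The exponent reaches $\alpha(1+j)-1$ for $j=1$, and otherwise only for $(d,j)=(2,0)$. In all cases Lemma~\ref{lem:euler} concludes the proof.
\end{proof}

\begin{cor}\label{cor:no}
The Euler product of the no-overlap zeta functions has abscissa of convergence $\alpha(F_{2,d})$ if and only if $d\notin\{3,4\}$.
\end{cor}
\begin{proof}
For $d=2$ there is only one overlap type. For $d\ge5$ the main terms have $\mu=(2,\dots,2)$, hence no overlap. For $d=3,4$ the only main term has $\nu_1=1>0=\mu_{d'}$, and all other terms are negligible.
\end{proof}

\section{Subgroup growth in higher class}\label{sec:high}

The goal of this section is Theorem~\ref{thm:main}. Until its proof is complete we assume $c\ge3$ and $h>71$. We put $\alpha=\alpha_{c,d}$, $k=\lfloor c/2\rfloor$, $v=R_k$, and $\tau=v-m$.

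\subsection{Overview of the proof}
By Lemma~\ref{lem:count} we must balance the number of lattices $H$ against the elementary divisors of $[H,H]$. A triangular basis of $H$ bounds the latter, but counting lattices by one such basis overcounts near~$L^*$. We therefore use two opposite triangular bases at once. Lemma~\ref{lem:GK} then gives a count that is exact at~$L^*$. As in class two, a weighting of pairs of basis vectors turns these bounds into one linear inequality.

\subsection{Elementary divisors of $[H,H]$}
Fix a homogeneous basis $(\be_b)$ of $U=L_1\oplus\dots\oplus L_{c-1}$, ordered by degree. Write $\deg b$ for the degree of $\be_b$, and $\hat\eps_b=\eps_{\deg b}$. For $H\supseteq L_c$ let $n^\pm=n^\pm(H\cap U)$.

\begin{dfn}
The \emph{partner} of a degree $i<c/2$ is $k+1$, except that it is $k+2$ if $d=2$, $c$ is odd, and $i<k$. If $i$ has partner $j$, the \emph{block} $(i,j)$ consists of the pairs $\{a,b\}$ with $\deg a=i$ and $\deg b=j$. For even $c$ there is also a block $(k,k)$, consisting of the pairs of distinct indices of degree~$k$. By a \emph{pair} we now mean a member of a block.

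A partition of the set of pairs into \emph{classes} is \emph{good} if the following hold.
\begin{itemize}
\item If $c\ne4$, each class lies in one block and has at most two members, which then differ in~$a$. Classes are singletons in the blocks $(i,j)$ with $j<2i$ and, if $d=2$, in the blocks $(1,6)$, $(3,6)$, and $(2,j)$.
\item If $c=4$, each class has at most one member in $(2,2)$ and at most two in $(1,3)$. If also $d=4$, at most five classes have three members.
\end{itemize}
\end{dfn}

\begin{lem}\label{lem:minor}
Fix $H$, a sign $\pm$, and weights $\omega_{ab}\ge0$ on the pairs, and put $x_b=\sum_a\omega_{ab}$. There is a good partition whose classes have total weights $\bar\omega_1\ge\bar\omega_2\ge\cdots$ satisfying
\[
\sum_l\bar\omega_l\delta_l\le\sum_bx_bn_b^\pm .
\]
\end{lem}
\begin{proof}
Let $H_i\subseteq L_i$ be the lattice of degree-$i$ components of those elements of $H\cap U$ that vanish in lower degrees (for $+$) or in higher degrees (for $-$). It has a triangular basis with exponents $n_b^\pm$, $\deg b=i$. By Lemma~\ref{lem:rearr} there is a basis $(z_b)_{\deg b=i}$ of each $L_i$ such that $H_i=\bigoplus p^{\lambda_b}\Z_pz_b$ and $\sum x_b\lambda_b\le\sum x_bn_b^\pm$. Gaussian elimination in order of increasing $\lambda_b$ makes the leading words of the $z_b$ modulo $p$ distinct.

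Use singleton classes in the blocks on which Lemma~\ref{lem:lie}(i) gives injectivity. In every other block, group the pairs by the leading word of $[z_a,z_b]$ modulo~$p$. For $c=4$, group all pairs of both blocks by leading words. The partition is good by Lemma~\ref{lem:lie}(ii). Here we use that $r_2=1$ for $d=2$, and that for $c=4$ a class of size three has leading word $w_1w_2w_3w_4$ with letters $w_1<w_2\le w_3<w_4$.

Pairs from distinct classes give brackets $[z_a,z_b]$ that are linearly independent modulo~$p$. This is clear within a block, and for $c=4$. Two blocks have the same total degree only if they are $(k,k)$ and $(k-1,k+1)$, or $(k,k+1)$ and $(k-1,k+2)$. The latter requires $d=2$, hence $k\ge4$. So for $c\ne4$ the directness in Lemma~\ref{lem:lie}(i) applies.

Lift $p^{\lambda_b}z_b$ to $y_b\in H$ with this lowest, respectively highest, component. Then $[y_a,y_b]$ has lowest, respectively highest, component $p^{\lambda_a+\lambda_b}[z_a,z_b]$. Take $l$ pairs from distinct classes. The coordinate matrix of the corresponding $[y_a,y_b]$ has a block triangular $l\times l$ minor of valuation $\sum(\lambda_a+\lambda_b)$. This sum is therefore at least $\delta_1+\dots+\delta_l$. Choose from each class a pair with least $\lambda_a+\lambda_b$. Summation by parts gives $\sum\bar\omega_l\delta_l\le\sum\omega_{ab}(\lambda_a+\lambda_b)=\sum x_b\lambda_b$.
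\end{proof}

\subsection{The weights}
Let $\theta\ge1$, and let $y=(y_b)$ be a real vector with $\sum\hat\eps_by_b=1/e$. Put
\[
X_b^-=\tau+\theta(b-1),\qquad X_b^+=\alpha-X_b^--y_b .
\]
In a block $(i,j)$ with $i<j$, set $\omega_{ab}^\pm=X_a^\pm/r_j$. There is one exception: for $(c,d)=(10,2)$ we set $\omega_{ab}^+=X_a^+X_b^+/\sum_{\deg b'=6}X_{b'}^+$. In the block $(k,k)$, with $r=r_k$, set
\[
\omega_{ab}^\pm=\frac{X_a^\pm+X_b^\pm}{r-2}-\frac{\sum_{\deg b'=k}X_{b'}^\pm}{(r-1)(r-2)} .
\]
Then $x_b^\pm=\sum_a\omega_{ab}^\pm$ equals $X_b^\pm$ for $b\le v$. Every pair has $\hat\eps_a+\hat\eps_b=1$. So the weights of both signs sum to $\sum\hat\eps_b(\alpha-y_b)$, which is $f(0)$ by \eqref{eq:f0}.

We call $y$ \emph{basic} if $y=\be_b/(e\hat\eps_b)$ with $b\le v$, or if $c$ is even and $y=\be_b-r_k^{-1}\sum_{\deg b'=k}\be_{b'}$ with $\deg b<k$. The next statement is purely numerical; it is proved in Section~\ref{sec:comp}.

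\begin{pro}\label{pro:num}
We have $\alpha\ge R_{c-1}$. Let $\theta$ be close enough to $1$ and $y$ close enough to a basic vector. Then the weights are non-negative, and $x_b^\pm\le X_b^\pm$ for all~$b$. For any choice of a good partition for each sign, $(\bar\omega_l^++\bar\omega_l^-)_l$ is admissible.
\end{pro}

\subsection{The degree of growth of $F_{c,d}$}

\begin{thm}\label{thm:main}
Let $c,d\ge2$ and $h>71$. Then $\alpha(F_{c,d})=\alpha_{c,d}$. The pole at this point is simple if the maximum in \eqref{eq:alpha} is attained once, and has order $e+1$ otherwise.
\end{thm}
\begin{proof}
By Theorem~\ref{thm:two} we may assume $c\ge3$. By Lemmas~\ref{lem:euler} and~\ref{lem:star}, it suffices to show that the number of proper subalgebras $\Lambda$ with $H=\Lambda+L_c\ne L^*$ is negligible. We count those with given $n^+$, $n^-$, and $\nu$; their index is $p^N$ with $N=|n^+|+|\nu|$.

Let $M$ and $M'$ be the maximum and minimum of $n_b^+/\hat\eps_b$ over $b\le v$, attained at $b_1$ and~$b_0$. A proper subalgebra does not project onto $L_1$, so $M\ge1$. There is a basic $y^0$ with $\sum y_b^0n_b^+=\max(M/e,1)$. Indeed, if $M\ge e$, take the first kind with $b=b_1$. Otherwise $e=2$ and $M=1$, so $n^+$ vanishes in degree $k$, and we take the second kind with $b=b_1$. For a small fixed $\eta>0$, put
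\[
\theta=1+\eta,\qquad y=y^0+\eta\Bigl(\be_{b_1}/\hat\eps_{b_1}-\be_{b_0}/\hat\eps_{b_0}+\sum_{b>v}\be_b\Bigr).
\]
By Lemma~\ref{lem:minor} and Proposition~\ref{pro:num}, each $H$ has an admissible sequence with $\sum\omega_l\delta_l\le\sum_b(X_b^+n_b^++X_b^-n_b^-)$. By Lemmas~\ref{lem:GK} and~\ref{lem:count}, the number of subalgebras in question is $O(N^{O(1)}p^{\alpha N+E})$, where
\begin{align*}
E&=-\alpha|n^+|+\hgt+\sum_b(X_b^+n_b^++X_b^-n_b^-)=-\eta\hgt-\sum_by_bn_b^+\\
&=-\max(M/e,1)-\eta\Bigl(M-M'+\hgt+\sum_{b>v}n_b^+\Bigr).
\end{align*}
We have $E<-1$ unless $M=M'\le e$, $\hgt=0$, and $n_b^+=0$ for $b>v$. In that case integrality forces $M=e$, and $H=L^*$ by Lemma~\ref{lem:GK}. Moreover, $E$ is at most a negative constant times $|n^+|$, and $N\le(2h+1)|n^+|$. Hence there is $\eta'>0$ such that $E\le-1-\eta'N$ for all $H\ne L^*$. For given $N$ there are only $O(N^{O(1)})$ triples $(n^+,n^-,\nu)$.
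\end{proof}

\begin{pro}\label{pro:sharp}
The group $F_{8,2}$ has $h=71$ and $\alpha(F_{8,2})\ge757/19>587/15=\alpha_{8,2}$.
\end{pro}
\begin{proof}
The lattice $H=pL+L_4+\dots+L_8$ has index $p^5$, and $[H,H]\subseteq pH+[L_4,L_4]$. As $r_4=3$, the space $H/(pH+[H,H])$ has dimension at least~$68$. Its subspaces of codimension $14$ give at least $p^{14\cdot54}=p^{756}$ subalgebras of index $p^{19}$, for every~$p$.
\end{proof}

\section{Explicit computations}\label{sec:comp}

We prove Proposition~\ref{pro:num}. After reducing it to two inequalities, we treat all but fourteen pairs $(c,d)$ by a uniform estimate and the rest individually.

\subsection{Two inequalities}
By continuity it suffices to consider $\theta=1$ and basic $y$, provided that we prove strict inequalities where these are needed. Let $I_j$ be the set of indices whose degree has partner~$j$. The first inequality is
\begin{equation}\tag{C}
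(1-|I_j|/r_j)(\alpha-\tau)\ge R_j\qquad(k<j<c).
\end{equation}
It implies $\alpha\ge R_{c-1}$ and $|I_j|<r_j$. For $\deg b=j$, the latter gives $x_b^-\le X_b^-$ for every $\theta$. Also $x_b^+\le|I_j|(\alpha-\tau)/r_j\le\alpha-\tau-R_j<X_b^+$.

Put $v'=R_{\lceil c/2\rceil-1}$. Apart from the exception for $(10,2)$, a block $(i,j)$ with $i<j$ has
\begin{equation}\label{eq:ij}
0<\omega_{ab}^+\le(\alpha-\tau)/r_j,\qquad0\le\omega_{ab}^-\le(\tau+v'-1)/r_j .
\end{equation}
In the block $(k,k)$ we have $r=r_k\ge6$. With $\xi_{ab}=(a+b-R_{k-1}-v-1)/(r-2)\in[-1,1]$,
\[
\omega_{ab}^-=\frac{v-1/2}{r-1}+\xi_{ab},\qquad
\omega_{ab}^+=\frac{\alpha-v+1/2}{r-1}-\xi_{ab}+\rho_{ab},
\]
where the contribution $\rho_{ab}$ of $y$ lies between $-1/(r-1)$ and $1/((r-1)(r-2))$. As $\alpha\ge R_{k+1}\ge v+r$, it follows that
\begin{equation}\label{eq:kk}
0<\omega_{ab}^+\le\frac{\alpha-v+1}{r-1}+1,\qquad0<\omega_{ab}^-\le\frac v{r-1}+1 .
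\end{equation}
With $\Omega(l)=\sum_{i\le l}(\bar\omega_i^++\bar\omega_i^-)$, admissibility follows from the second inequality,
\begin{equation}\tag{M}
\Omega(l)<G(l)\qquad(1\le l<u-1).
\end{equation}

\subsection{Large Hirsch length}
Define $\kappa$ by
\[
\kappa=\begin{cases}
r_{k+1}/2&c\text{ odd},\ d\ge3,\\
\min(r_{k+1},r_{k+2}/2)&c\text{ odd},\ d=2,\\
\min(r_k-1,r_{k+1}/2)&c\ge6\text{ even},\\
\bigl(1/(r_2-1)+2/r_3\bigr)^{-1}&c=4 .
\end{cases}
\]
By \eqref{eq:ij} and \eqref{eq:kk}, we have $\bar\omega_1^+\le\alpha/\kappa$ and $\bar\omega_1^-\le2v/\kappa$.

\begin{lem}\label{lem:large}
Inequalities \textup{(C)} and \textup{(M)} hold if
\[
\textup{(a)}\ \ h\ge20v,\qquad\textup{(b)}\ \ \kappa^2m\ge4h,\qquad\textup{(c)}\ \ 0.6\,(1-|I_j|/r_j)\,h\ge R_j\ \ (k<j<c).
\]
\end{lem}
\begin{proof}
From \eqref{eq:f0} and the bounds on $f(0)$ we get $2\sqrt{m\alpha}-1<u<2\sqrt{m\alpha}$. As $h=\alpha+u$ and $m\le h/20$, this forces $\alpha>0.64h\ge12.8v$. Since $\tau\le v/2$, (C) follows from~(c). Next, $m\ge v/2$ gives $u>5v-1\ge4.5v$, so that $(\alpha+2v)^2\le\alpha(\alpha+u)=\alpha h$. By (b),
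\[
\frac{\alpha+2v}\kappa\le\frac{\sqrt{m\alpha}}2<\frac{u+1}4\le\frac{f(0)}{u-1}.
\]
Now (M) follows from the concavity of~$G$.
\end{proof}

Witt's formula and induction on $i$ give $r_i\le d^i/i\le R_i$ and
\[
\begin{array}{lll}
r_i\ge\frac89d^i/i\quad(i\ge3),&R_i\le\frac53d^i/i&\text{for }d\ge3,\\[3pt]
r_i\ge\frac78\,2^i/i,&\frac74\,2^i/i\le R_i\le\frac{12}5\,2^i/i&\text{for }d=2,\ i\ge7 .
\end{array}
\]
These yield the following lower bounds for $\kappa$ and $m$ in the ranges shown. In each row, (b) follows from the last column, which holds throughout the range.
{\small\[
\begin{array}{l|c|c|l}
\text{range}&\kappa\ge&m\ge&\text{sufficient for (b)}\\\hline
c=3,\ d\ge7&d(d-1)/4&d&3d^2(d-1)^2\ge32(d+1)(2d+1)\\
c=4,\ d\ge8&0.3d^2&d(d+3)/4&d(d+3)\ge75\\
(*),\ c\text{ odd}&\frac49d^{k+1}/(k+1)&d^k/k&(2k+1)d^{k+1}\ge34k(k+1)^2\\
(*),\ c\text{ even}&\frac56d^k/k&d^k/(2k)&d^k\ge9.6k^2\\
d=2,\ c\ge17\text{ odd}&\frac78\,2^{k+1}/(k+2)&\frac74\,2^k/k&2^{k+1}\ge3.6(k+2)^2\\
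d=2,\ c\ge18\text{ even}&\frac78\,2^k/(k+1)&\frac54\,2^k/k&2^k\ge5.1(k+1)^2
\end{array}
\]}%
Here $(*)$ comprises the pairs with $c,d\ge5$, those with $c\ge7$ and $d\ge4$, and those with $c\ge10$ and $d\ge3$.

For $c=3$, conditions (a) and (c) read $(d+1)(2d+1)\ge120$ and $(d-3)(2d+1)\ge5(d-1)$. For $c=4$, (a) holds because $r_4\ge20v$. For $c\ge5$ it holds because $h/v\ge d^{c-k}/6\ge125/6$.

It remains to check (c) for $c\ge4$. If $d\ge3$, then $R_{j-1}\le\gamma r_j$ for $j>k$, where $\gamma=15(k+1)/(8kd)$. So $R_{j-1}\le R_j\gamma/(1+\gamma)$, and it suffices that $0.6(1-\gamma)\ge(\gamma/(1+\gamma))^{c-k-1}$. This holds, as $\gamma\le0.36$ for $c=4$, $\gamma\le0.57$ for $c=5,6$, and $\gamma\le0.75$ for $c\ge7$. If $d=2$, the bounds above give $R_{c-1}\le0.6h$, $|I_j|\le0.9r_j$, and $R_{k+2}\le0.06h$, and (c) follows.

Direct substitution shows that (a)--(c) also hold for $(c,d)=(4,7)$, $(6,4)$, $(8,3)$, $(9,3)$, $(15,2)$, and $(16,2)$.

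\subsection{The remaining fourteen pairs}
These are $(4,4)$ and the thirteen pairs in the table below. Substitution gives (C) for all of them except $(5,3)$ and $(10,2)$. In these two cases $\alpha-\tau\ge R_{c-1}$ and $|I_{k+1}|<r_{k+1}$ still hold, and we check $x_b^+<X_b^+$ in degree $k+1$ directly. For $(5,3)$ we have $x_b^+\le(6\alpha-15)/8<\alpha-13\le X_b^+$. For $(10,2)$ we have
\[
\sum_{a\le8}X_a^+\le8(\alpha-3)-28<9(\alpha-21)=\sum_{\deg b=6}X_b^+ .
\]

Suppose that, for each sign, all classes have weight at most $w_0^\pm$, and all but at most $l_0$ \emph{heavy} classes have weight at most $w_1^\pm$. Let $w_i\ge w_i^++w_i^-$. By concavity, (M) holds if
\[
l_0w_0<G(l_0)\quad(\text{or }l_0=0)\qquad\text{and}\qquad T:=l_0w_0+(u-1-l_0)w_1<f(0).
\]
For $(4,5)$, $(4,6)$, and $(6,3)$, the heavy classes are those meeting the block $(k,k)$. For $(5,3)$ and $(7,3)$ they are the classes of size two. For $d=2$ and $c\ne13$ they are the classes of size two together with those in the block involving degree~$k$. In the other cases there are none.

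The $w_i$ come from \eqref{eq:ij} and \eqref{eq:kk}, with two adjustments. For $(5,3)$, the members of a class differ in $a$, so $w_0^+=(2\alpha-1)/8$, while $w_0^-=w_1^-=5/8$. For $(10,2)$ we have $w_1^+=(\alpha-3)(\alpha-17)/(9(\alpha-21))$. In the table, $G(l_0)$ and $f(0)$ are rounded down, and $w_0$, $w_1$, $l_0w_0$, $T$ are rounded up.
{\small\[
\begin{array}{c|r|c|r|r|r|rr|rr}
(c,d)&h&\alpha&l_0&w_0&w_1&l_0w_0&G(l_0)&T&f(0)\\\hline
(3,6)&91&1315/24&0&&7.98&&&281&327\\
(4,5)&205&12169/92&45&23.63&6.82&1064&1130&1246&1322\\
(4,6)&406&42657/151&105&30.47&8.22&3200&3727&3344&3813\\
(5,3)&80&1072/23&12&12.16&6.46&146&164&277.7&278.6\\
(5,4)&294&11206/55&0&&21.28&&&1900&2036\\
(6,3)&196&3757/30&28&20.04&14.48&562&794&1166&1251\\
(7,3)&508&31028/85&54&42.01&21.01&2269&3131&4117&5109\\
(9,2)&127&2551/33&18&14.06&9.37&254&366&541&617\\
(10,2)&226&14881/102&15&31.38&17.50&471&544&1593&1604\\
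(11,2)&412&21988/77&90&33.18&16.59&2987&3664&3575&3996\\
(12,2)&747&130493/239&72&70.38&31.06&5068&5940&9044&10100\\
(13,2)&1377&190477/179&0&&72.41&&&22584&24473\\
(14,2)&2538&1164331/574&258&138.05&68.35&35617&49090&52742&64909
\end{array}
\]}

Finally let $(c,d)=(4,4)$, so that $h=90$ and $\alpha=2699/52$. The two bounds in \eqref{eq:ij} sum to less than $2.75$. The block $(2,2)$ has $15$ pairs, and the bounds for $\omega_{ab}^++\xi_{ab}$ and $\omega_{ab}^--\xi_{ab}$ sum to less than $10.44$. The positive $\xi_{ab}$ sum to $13/4$, and the negative ones to $-13/4$. At most five classes have three members. For either sign, the resulting bound for $l$ classes is largest when $l'=\min(l,15)$ of them meet the block $(2,2)$. Hence
\[
\Omega(l)\le10.44\,l'+\min(2l',6.5)+2.75\bigl(2l-\max(l'-5,0)\bigr).
\]
The right-hand side is piecewise linear, with corners at $3.25$, $5$, and $15$. At these points and at $u-1$ it is at most $58.4$, $86.2$, $218.1$, and $339.7$, whereas $G$ is at least $59.4$, $89.1$, $229.6$, and $362.8$. This proves (M) and completes the proof of Proposition~\ref{pro:num}.\qed

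\end{document}
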